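# Wigner order in the one-dimensional electron gas: a proof of Schulz's exp(−c√log) law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schulz predicted in 1993 that crystalline correlations in the ground state of the one-dimensional electron gas with $1/r$ repulsion decay like $\exp(-c\sqrt{\log L})$. We prove this law, with the exact constant, for the thin wire and for spin-polarized wires with a convex effective interaction. The upper bound holds at every density. The matching lower bound holds for the electron density at low density, and for a local many-electron observable at every density. For interactions $r^{-s}$ with $0<s<1$ we prove true long-range order at every density. The Coulomb interaction is therefore exactly where Wigner crystallization is lost.

## 1. Introduction

### The model

Put $N\ge2$ spinless fermions on the circle $\mathbb R/N\mathbb Z$, with Hamiltonian
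$$H=-\frac12\sum_{j=1}^N\partial_j^2+\lambda\sum_{i<j}w_N(x_i-x_j),\qquad\lambda>0 .$$
As usual, the boundary conditions are periodic for odd $N$ and antiperiodic for even $N$. Equivalently, $H$ acts on symmetric periodic functions that vanish at collisions.

The interaction $w$ is smooth on $(0,\infty)$ and satisfies, for some $0<s\le1$ and $A\ge0$,
$$\frac{s(s+1)}{(r+A)^{s+2}}\le w''(r)\le\frac{s(s+1)}{r^{s+2}}.\tag{1}$$
Its Ewald sum $w_N$ is the even $N$-periodic function with $w_N''(r)=\sum_{m\in\mathbb Z}w''(|r+mN|)$ on $(0,N)$. A neutralizing background only adds a constant to $H$.

Condition (1) covers $w=r^{-s}$. With $s=1$ it also covers $1/(r+A)$ and, with $A=2b$, the harmonic-wire potential $\int_0^\infty e^{-rt-b^2t^2}dt$.

The main example is the thin wire, $w=1/r$. There $\lambda=2r_s$ is the mean spacing in Bohr radii, so large $\lambda$ means low density. For this interaction, finite energy forces every wave function to vanish at collisions. Hence the positions have the same law in every ground state of spin-½ electrons, and our results apply to those too.

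Write $\mathbb E$ for expectation in the ground state. Lift the particles to an increasing sequence with $x_{j+N}=x_j+N$. For an integer $R\ge1$, let
$$y_j=\frac{x_j+\dots+x_{j+R-1}}R$$
be the centre of mass of $R$ consecutive particles. For integers $n$ and $L$, we measure crystalline order by
$$G_R(n)=\mathbb E\,e^{2\pi i(y_n-y_0)},\qquad P_R(L)=\mathbb E\Big|\frac1L\sum_{j:\;y_j\in[0,L)}e^{2\pi iy_j}\Big|^2 .$$
Thus $P_1(L)$ is the normalized intensity of the first diffraction peak of a window of length $L$. In terms of the structure factor $S(k)=N^{-1}\mathbb E|\sum_{j=1}^Ne^{ikx_j}|^2$, we have $P_1(N)=S(2\pi)/N$. The wave number $2\pi$ is $4k_F$ for unpolarized electrons.

### Previous results

Wigner [20] proposed that electrons crystallize at low density. Using bosonization, Schulz [19] predicted that in a wire with a Coulomb tail the $4k_F$ correlations decay like $\exp(-c\sqrt{\log L})$, more slowly than any power. Quantum Monte Carlo studies [9, 15] support this prediction. I know of no rigorous proof of either the upper or the lower bound.

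The rigorous crystallization results closest to ours concern potentials that grow at infinity.

- For quantum particles with potential $-|x|$, symmetry breaking was proved by Brascamp and Lieb [7] at low density and by Jansen and Jung [12] at all densities.
- For classical particles with potential $-|x|^a$, the case $a=1$ is due to Kunz [14] and Aizenman and Martin [2]. Dereudre and Digneaux [11] treated $1\le a<2$. Pei [17] recently proved bounded displacements for $0<a<1$, and a Bragg peak at low temperature.

For the classical gas with potential $r^{-s}$, $0<s<1$, Boursier [6] proved decay of correlations.

### New results

**Theorem 1 (Coulomb tail).** Let $s=1$, $\lambda>0$, $R\ge1$ and
$$c_\lambda=2\pi\sqrt{2/\lambda}.$$
There are constants $K,L_0$ depending only on $A,\lambda,R$, and a constant $\Lambda$ depending only on $A$, such that the following hold whenever $L_0\le n\le N/2$ and $L_0\le L\le N$.

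(a) $\displaystyle\Big|\operatorname{Var}(x_n-x_0)-\frac{c_\lambda}{2\pi^2}\sqrt{\log n}\Big|\le K$.

(b) We have
$$|G_R(n)|\le e^{-c_\lambda\sqrt{\log n}+K(\log n)^{1/4}},\qquad P_R(L)\le e^{-c_\lambda\sqrt{\log L}+K(\log L)^{1/4}}.$$

(c) If $\lambda(1+\log R)\ge\Lambda$, then also
$$|G_R(n)|\ge e^{-c_\lambda\sqrt{\log n}-K(\log n)^{1/4}},\qquad P_R(L)\ge e^{-c_\lambda\sqrt{\log L}-K(\log L)^{1/4}}.$$

The condition in (c) holds with $R=1$ at low density. At any density it holds for a fixed $R$ independent of $N$. In particular, for the thin wire at every sufficiently large fixed $r_s$,
$$S(4k_F)=N\exp\Big(-2\pi\sqrt{\frac{\log N}{r_s}}+O\big((\log N)^{1/4}\big)\Big).$$
The leading constant has no anharmonic correction.

**Theorem 2 (slower decay).** Let $0<s<1$. There is $C=C(s,A)$ such that, for all $\lambda>0$ and all $N$, the number of particles in any interval has variance at most $\frac13+C\lambda^{-1/2}$. Moreover, for every $R$, both
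$$\inf_{N,n}\operatorname{Re}G_R(n)\qquad\text{and}\qquad\liminf_{L\to\infty}\inf_{N\ge L}P_R(L)$$
are at least $1-C\lambda^{-1/2}R^{-(1-s)/2}$.

So for $s<1$ there is long-range order at every density, and the density itself has a Bragg peak when $\lambda$ is large. By Aizenman, Goldstein and Lebowitz [1], the variance bound also implies that every infinite-volume limit of the point process decomposes into periodic states that are not translation invariant.

**Scope.** We do not prove the lower bound for $R=1$ at high density, or pointwise asymptotics for the unlabelled pair correlation function. Convexity is essential, so the regularization $(r^2+d^2)^{-1/2}$ used in [19] is not covered.

### Method

Our setup resembles the approach of Côte, Courtès, Ferriere, Godard-Cadillac and Privat [10] to chains of magnetic colloids. They order the particles, bound the Hessian of the long-range energy by explicit power laws, and invert it uniformly in $N$ to compare with the equally spaced chain.

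Section 3 bounds an inverse Hessian on imaginary-time paths. It uses the Brascamp–Lieb inequality [8] and a comparison of random with deterministic resistances, as Pei [17] does for the classical gas. Section 4 shows that the resulting variance bound is sharp, using the third-moment sum rule [18].

A divergent variance alone does not determine $G_R$ or $P_R$, because the ground state is not Gaussian. The main new step, in Section 5, is a dyadic recursion that derives the Debye–Waller formula from the inverse-Hessian bound. Its Haar decomposition is in the spirit of the multiscale Poincaré inequality [3]. For characteristic functions of short-range gradient fields, by other methods, see [21].

**Constants.** The constants $c,C$ depend only on $s$ and $A$, except as specified in Section 5. The constant $K$ and the $O(\cdot)$ terms may also depend on $\lambda$ and $R$. None depends on $N$.

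## 2. Ordered coordinates

Write $x_j=j+\theta+u_j$, where $u$ lies in
$$\mathcal V=\Big\{u\in\mathbb R^{\mathbb Z/N\mathbb Z}:\sum_ju_j=0\Big\}.$$
The ordering says that $u$ belongs to the simplex $\Omega=\{u\in\mathcal V:1+u_{j+1}-u_j>0\ \text{for all }j\}$. Relabelling shifts $u$ cyclically and changes $\theta$ by an integer, so we take $\theta\in[0,1)$.

The potential energy is a shift-invariant function $U(u)$, with Hessian
$$\nabla^2U[v]=\lambda\sum_{j=1}^N\sum_{n\ge1}w''(x_{j+n}-x_j)\,(v_{j+n}-v_j)^2 .\tag{2}$$
Thus $U$ is convex. Shift invariance gives $\nabla U(0)=0$. We normalize $U(0)=0$, so that $U\ge0$.

Let $\psi>0$ be the normalized Dirichlet ground state of $-\frac12\Delta+U$ on $\Omega$, with energy $E_0$. By uniqueness it is shift invariant. The full Laplacian is $N^{-1}\partial_\theta^2+\Delta_u$, so $\psi(u)$ is a positive eigenfunction of $H$ and hence its ground state.

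Consequently $\theta$ is uniform and independent of $u$, while $u$ is stationary and centred, with density $\psi^2$. Put $d_n=x_n-x_0$, so that $\mathbb Ed_n=n$.

The function $\psi$ is log-concave [8, Theorem 6.1]. By Borell's inequality [5], every affine function $X$ of $u$ satisfies
$$\|X\|_p\le C_p\|X\|_1\qquad(1\le p<\infty),\tag{3}$$
where $C_p$ depends only on $p$. Here $\|\cdot\|_p$ is the norm in $L^p(\mathbb E)$, and $|\cdot|$ will denote the Euclidean norm.

Let $Q=\big(\frac{2\pi}N\mathbb Z\cap(-\pi,\pi]\big)\setminus\{0\}$, and let $\hat g$ be the unitary discrete Fourier transform of $g$. Set
$$\langle f\rangle=\frac1N\sum_{q\in Q}f(q),\qquad T(q)=\mathbb E|\hat u(q)|^2,\qquad\ell(q)=2+\log\frac\pi{|q|},\qquad\varepsilon=\lambda^{-1/2}.$$
We use three elementary facts.

- For a convolution $B$ with multiplier $B(q)$, we have $\mathbb E|(Bu)_0|^2=\langle|B|^2T\rangle$.
- If $f\ge0$ is nonincreasing in $|q|$, then $\langle f\rangle\le\frac1\pi\int_0^\pi f$.
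- The multiplier $\chi_R(q)=R^{-1}\sum_{a=0}^{R-1}e^{iqa}$ satisfies $|\chi_R|\le\min\big(1,\frac\pi{R|q|}\big)$ and $1-|\chi_R|^2\le R^2q^2$.

Finally, we need the classical identity for the energy of the one-dimensional plasma (compare [14]):
$$\frac1N\sum_{k\in\frac{2\pi}N\mathbb Z\setminus\{0\}}\frac{S(k)}{k^2}=\mathbb Eu_0^2+\frac1{12}.\tag{4}$$
To prove it, put $\mathcal E(x)=j+\frac12+\theta-x$ on $(x_j,x_{j+1})$. Then $\mathcal E'=\sum_j\delta_{x_j}-1$. Direct integration gives
$$\int_0^N\mathcal E=0,\qquad\int_0^N\mathcal E^2=\sum_{j=1}^N\Big(u_j^2+\frac1{12}\Big).$$
Parseval's identity gives (4). By rotation invariance, both sides of (4) equal $\mathbb E\,\mathcal E(x)^2$ for every $x$.

## 3. Inverting the Hessian on path space

Given $\kappa_n>0$ with $\sup_nn^{s+2}\kappa_n<\infty$, define
$$\omega(q)^2=\sum_{n\ge1}\kappa_n|e^{iqn}-1|^2,\qquad\Gamma[g]=\sum_{q\in Q}\frac{|\hat g(q)|^2}{2\omega(q)},\qquad\rho_n=\frac{\kappa_n}{\lambda w''(d_n)} .$$
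The form $\Gamma$ is the ground-state covariance of the harmonic chain with spring constants $\kappa_n$.

**Lemma 3.**

(i) If $\mathbb E\rho_n\le1$ for all $n$, then $T(q)\le1/(2\omega(q))$.

(ii) Let $F\in C^1(\mathcal V;\mathbb C)$. Suppose that $\nabla F=\sum_ac_a(u)b_a$, with finitely many fixed vectors $b_a\in\mathcal V$ and $\sum_a|c_a(u)|^2\le M$. Then
$$\operatorname{Var}F\le\mathbb E\,\Gamma[\nabla F]+M\,\sup_n\mathbb E(\rho_n-1)_+\sum_a\Gamma[b_a].$$

*Proof.* Fix $N$ and $\tau>0$, and let $\delta=\tau/J$ with $J$ a large integer. On $\Omega^{2J+1}$ take the probability density proportional to $e^{-\mathcal A}$, where
$$\mathcal A=\sum_{t=-J}^{J-1}\frac{|u^{t+1}-u^t|^2}{2\delta}+\sum_{t=-J}^J\delta_tU(u^t)-\log\psi(u^{-J})-\log\psi(u^J).$$
Here $\delta_t=\delta$, except that $\delta_{\pm J}=\delta/2$.

Set $U=+\infty$ outside $\Omega$ and $\Pi=e^{-\delta U/2}e^{\delta\Delta/2}e^{-\delta U/2}$. The density of $u^t$ is proportional to $(\Pi^{J+t}\psi)(\Pi^{J-t}\psi)$. The Trotter–Kato product formula for form sums [13] converges locally uniformly in time, so
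$$\max_{0\le a\le2J}\|\Pi^a\psi-e^{-a\delta E_0}\psi\|_{L^2(\Omega)}\to0\qquad(J\to\infty).$$
Hence the law of $u^t$ tends to $\psi^2$ in total variation, uniformly in $t$.

The Brascamp–Lieb inequality ([8]; see [4] for convex domains) applies to a $C^2$ action with positive definite Hessian on an open convex set. It gives
$$\operatorname{Var}F(u^0)\le\mathbb E\sup_v\big\{2g\cdot v^0-\nabla^2\mathcal A[v]\big\},\qquad g=\nabla F(u^0).\tag{5}$$
For complex $F$ we add the inequalities for its real and imaginary parts.

Let $\rho^t_{j,n}=\kappa_n/\big(\lambda w''(n+u^t_{j+n}-u^t_j)\big)$. By (2) and the log-concavity of $\psi$,
$$\nabla^2\mathcal A[v]\ge\sum_t\frac{|v^{t+1}-v^t|^2}\delta+\sum_{t,j,n}\frac{\delta_t\kappa_n}{\rho^t_{j,n}}\,|v^t_{j+n}-v^t_j|^2 .$$
Let $\mathcal B$ be the form on the right with every $\rho$ replaced by $1$. Define $\Phi=\Phi_g$, linear in $g$, by $\mathcal B(\Phi,v)=g\cdot v^0$ for all $v$. Apply $2ab-b^2/\rho\le\rho a^2$ term by term. This bounds the supremum in (5) by
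$$\mathcal B[\Phi]+\sum_{t,j,n}\delta_t\kappa_n(\rho^t_{j,n}-1)\,|\Phi^t_{j+n}-\Phi^t_j|^2.\tag{6}$$

If $F$ is linear, then $\Phi$ is deterministic. The expectation of the sum in (6) is then at most $\mathcal B[\Phi]\sup_{t,j,n}(\mathbb E\rho^t_{j,n}-1)_+$.

In case (ii), $\Phi=\sum_ac_a\Phi_{b_a}$. By Cauchy–Schwarz in $a$, the expectation of the sum is at most
$$M\sup_{t,j,n}\mathbb E(\rho^t_{j,n}-1)_+\sum_a\mathcal B[\Phi_{b_a}].$$

At fixed $N$, the variables $\rho^t_{j,n}$ are uniformly bounded, since $d_n\le n+N$. These suprema therefore converge to their ground-state values as $J\to\infty$.

The form $\mathcal B$ is diagonal in $q$. In mode $q$, $\Phi^t$ is proportional to $\cosh((J-|t|)\mu)$, where $\cosh\mu=1+\delta^2\omega^2/2$. Hence
$$\mathcal B[\Phi_g]=\sum_q|\hat g(q)|^2\frac{\delta\coth(J\mu)}{2\sinh\mu}\ \xrightarrow[J\to\infty]{}\ \sum_q|\hat g(q)|^2\frac{\coth(\tau\omega)}{2\omega}.$$
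Now let $\tau\to\infty$. This proves (ii), and taking $F=\hat u(q)$ proves (i). ∎

By (1) and (3), $\mathbb E[1/w''(d_n)]\le Cn^{s+2}$. So Lemma 3(i) applies with $\kappa_n=c\lambda n^{-s-2}$. For this choice, $\omega(q)^2\ge c\lambda q^2\sum_{n\le\pi/|q|}n^{-s}$. Therefore
$$T(q)\le\frac{C\varepsilon}{|q|^{(1+s)/2}}\quad(s<1),\qquad T(q)\le\frac{C\varepsilon}{|q|\sqrt{\ell(q)}}\quad(s=1).\tag{7}$$
In both cases, the formula $\operatorname{Var}d_n=\langle|e^{iqn}-1|^2T\rangle$ and (3) give, for all $n\ge1$,
$$\|d_n-n\|_p^2\le CC_p^2\,\varepsilon\sqrt{\log2n}.\tag{8}$$

Next we pass from spatial windows to windows of labels. Put $P_R^\circ(L)=\mathbb E\big|L^{-1}\sum_{j=1}^Le^{2\pi iy_j}\big|^2$. We claim that
$$|P_R(L)-P^\circ_R(L)|\le K\,\frac{\log2L}L.\tag{9}$$
Let $\Delta_n=y_n-y_0-n$. Averaging over $\theta$ and using stationarity gives
$$L^2P_R(L)=\sum_{n\in\mathbb Z}\mathbb E\big[(L-|n+\Delta_n|)_+\,e^{2\pi i\Delta_n}\big].$$
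The same formula with weight $(L-|n|)_+$ gives $L^2P_R^\circ(L)$. For $|n|\le2L$, the terms differ by at most $\|\Delta_n\|_2$. For $|n|>2L$, they differ by at most $4L\|\Delta_n\|_2^2/n^2$, by Chebyshev's inequality. Since $\|\Delta_n\|_2^2\le\operatorname{Var}d_{|n|}$, (8) proves (9).

**Proof of Theorem 2.** By (7), $\mathbb Eu_0^2=\langle T\rangle\le C\varepsilon$. The number of particles in $(a,b]$ is $b-a+\mathcal E(b)-\mathcal E(a)$, so its variance is at most $4(\mathbb Eu_0^2+\frac1{12})$.

Also by (7),
$$1-\operatorname{Re}G_R(n)\le2\pi^2\,\mathbb E\Delta_n^2\le8\pi^2\langle|\chi_R|^2T\rangle\le C\varepsilon R^{-(1-s)/2}.$$
Finally, $P_R^\circ(L)$ is an average of the numbers $\operatorname{Re}G_R(i-j)$, so (9) completes the proof. ∎

## 4. The exact Coulomb fluctuations

From now on $s=1$. Put
$$T_0(q)=\big(8\lambda q^2\ell(q)\big)^{-1/2},\qquad\gamma=\frac1{\pi\sqrt{2\lambda}}=\frac{c_\lambda}{4\pi^2}.$$

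**Proposition 4.** For every $\lambda>0$, we have $\langle|T-T_0|\rangle\le K$.

*Proof.* **Step 1: an upper bound on $T$.** By (8), $\mathbb E(d_n+A)^3\le n^3+Kn^2$. Thus Lemma 3(i) applies with $\kappa_n=2\lambda/(n^3+Kn^2)$, for which
$$\omega(q)^2\ge2\lambda q^2\sum_{n\le1/|q|}\frac{1-q^2n^2}{n+K}\ge2\lambda q^2(\ell(q)-K).$$
Using (7) where $\ell(q)$ is bounded, we obtain
$$T\le T_0\,(1+K/\ell).\tag{10}$$

**Step 2: small distances.** Use the trial state $\prod_j\zeta(x_j-j)$, symmetrized, with $\zeta$ smooth and supported in $(-\frac14,\frac14)$. On its support $U\le KN$, by (1), (2) and Taylor's formula. Therefore $\frac12\int|\nabla\psi|^2\le E_0\le KN$.

Hardy's inequality in each coordinate gives $N\,\mathbb Ed_1^{-2}\le4\int|\nabla\psi|^2$. By Jensen's inequality, and then by Cauchy–Schwarz and (8),
$$\mathbb Ed_n^{-2}\le\frac K{n^2},\qquad\mathbb Ed_n^{-1}=\frac1n+\frac1{n^2}\,\mathbb E\frac{(d_n-n)^2}{d_n}\le\frac1n+\frac K{n^2}.\tag{11}$$

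**Step 3: a lower bound on $S$.** Fix $k\in Q$, and put
$$\xi(x)=\sqrt2\cos kx,\qquad F=\frac{\sqrt2}k\sum_{j=1}^N\sin kx_j .$$
Let $\nu_p$ be the $p$-th moment of the spectral measure of $H-E_0$ in the vector $F\psi$. Rotation invariance gives
$$\nu_0=NS(k)/k^2,\qquad\nu_1=\tfrac12\mathbb E|\nabla F|^2=N/2 .$$
We also have $(H-E_0)F\psi=-\mathcal D\psi$, where $\mathcal D=\sum_j\big(\xi(x_j)\partial_j+\frac12\xi'(x_j)\big)$. Hence $\nu_3=\mathcal Q[\mathcal D\psi]$, where $\mathcal Q$ is the closed quadratic form of $H-E_0$.

Let $\varphi_t$ be the flow of $\xi$ on the circle. Define $\psi_t$ by
$$\psi_t(\varphi_t(x_1),\dots,\varphi_t(x_N))\prod_j\varphi_t'(x_j)^{1/2}=\psi(x).$$
This deformation preserves the norm and the Dirichlet condition, and $(\psi_t-\psi)/t\to-\mathcal D\psi$ in $L^2$. Put $e(t)=\mathcal Q[\psi_t]=\mathcal Q[\psi_t-\psi]$. A change of variables gives
$$e(t)+E_0=\frac12\sum_j\int\frac1{\varphi_t'(x_j)^2}\Big|\partial_j\psi-\frac{\varphi_t''(x_j)}{2\varphi_t'(x_j)}\psi\Big|^2+\lambda\,\mathbb E\sum_{i<j}w_N\big(\varphi_t(x_j)-\varphi_t(x_i)\big).$$

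This expression is $C^2$ in $t$. Indeed, the first two derivatives of a pair term at small distance $r$ are bounded by a multiple of $1/r$, which is integrable by (11). Since $e\ge0=e(0)$, lower semicontinuity of $\mathcal Q$ gives $\nu_3\le e''(0)/2$.

To estimate $e''(0)$, expand $\varphi_t=\mathrm{id}+t\xi+\frac12t^2\xi\xi'+\cdots$. By Step 2, the kinetic term contributes at most $Kk^2N$.

In the potential term, average over rotations of the circle. The part containing $w_N'$ vanishes, because $\xi\xi'$ has mean zero. The factor $(\xi(x_j)-\xi(x_i))^2$ averages to $|e^{ik(x_j-x_i)}-1|^2$. Thus
$$\frac{e''(0)}N\le Kk^2+\lambda\sum_{n\ge1}\mathbb E\big[w''(d_n)\,|e^{ikd_n}-1|^2\big].$$
Use $|e^{iz}-1|^2\le z^2$ for $n\le1/|k|$, and $|e^{iz}-1|^2\le2|z|$ for larger $n$. With (1) and (11), this gives
$$e''(0)\le2\lambda Nk^2(\ell(k)+K).$$
Hölder's inequality $\nu_1^3\le\nu_0^2\nu_3$ now yields
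$$S(k)/k^2\ge T_0(k)\,(1-K/\ell(k)).\tag{12}$$

**Step 4: conclusion.** We have $\langle T_0/\ell\rangle\le K$. So (10) gives $\langle(T-T_0)_+\rangle\le K$. Next, (4) and (12) give $\langle T\rangle=\mathbb Eu_0^2\ge\langle T_0\rangle-K$. The identity $|z|=2z_+-z$ finishes the proof. ∎

**Corollary 5.** For $1\le n\le N/2$ and $1\le L\le N$,
$$\operatorname{Var}(y_n-y_0)=2\gamma\sqrt{\log n}+O(1),\qquad\big\langle T|\chi_R|^2(1-|\chi_L|^2)\big\rangle=\gamma\sqrt{\log L}+O(1).\tag{13}$$

*Proof.* The variance equals $2\langle T|\chi_R|^2(1-\cos qn)\rangle$. By Proposition 4 and the bound $1-|\chi_R|^2\le R^2q^2$, we may replace $T|\chi_R|^2$ by $T_0$ in both expressions, at cost $O(1)$. The frequencies $|q|\le1/n$, respectively $|q|\le1/L$, then contribute $O(1)$.

Since $T_0$ decreases in $|q|$,
$$\langle T_01_{|q|>1/L}\rangle=\frac1\pi\int_{1/L}^\pi T_0+O\Big(\frac{T_0(1/L)}N\Big)=\gamma\sqrt{\log L}+O(1).$$
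Also $\langle T_0|\chi_L|^21_{|q|>1/L}\rangle=O(1)$.

Finally, sums of $\cos qn$ over consecutive frequencies are bounded by $1/\sin(\pi n/N)\le N/(2n)$. Abel summation therefore gives $\langle T_0\cos(qn)1_{|q|>1/n}\rangle=O(T_0(1/n)/n)=O(1)$. ∎

Taking $R=1$ proves Theorem 1(a).

## 5. The Debye–Waller recursion

Let $h=Bu$, where $B$ is any real convolution with $|B(q)|\le4\pi|\chi_R(q)|$. Put
$$\sigma_k^2=\frac\varepsilon{\sqrt{1+k+\log R}},\qquad\beta(q)=\frac\varepsilon{|q|\sqrt{\ell(q)+\log R}},\qquad\|g\|_*^2=\sum_{q\in Q}\beta(q)|\hat g(q)|^2 .$$
Since $\sigma_0^{-4}=\lambda(1+\log R)$, the hypothesis of Theorem 1(c) says that $\sigma_0$ is small.

From now on, $C$ may also depend on an upper bound for $\sigma_0$. In particular, when $\sigma_0\le1$ it depends only on $A$. No constant depends on $B$. We shall use
$$\sigma_k^2\le\sigma_j^2\le\sqrt{k-j+1}\;\sigma_k^2\qquad(0\le j\le k).\tag{14}$$

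Because $\log R\le\ell(q)+\log_+(R|q|)$, the bound on $\chi_R$ and (7) give
$$|B|^2T\le\frac{C\varepsilon|B|^2}{|q|\sqrt\ell}\le C\beta\le\frac{C\sigma_0^2}{|q|}.\tag{15}$$

Suppose $g$ is supported on disjoint intervals of length $2^j$ and has sum zero on each. Then
$$\|g\|_*^2\le C\,2^j\sigma_j^2\,|g|^2.\tag{16}$$
Indeed, partial summation gives $g_a=p_a-p_{a-1}$ with $|p|\le2^j|g|$. Hence $\sum_qq^{-2}|\hat g(q)|^2\le4^j|g|^2$. Since $\beta$ decreases and $|q|\beta$ increases in $|q|$, we have $\beta(q)\le\beta(2^{-j})(1+4^{-j}q^{-2})$. These two bounds prove (16).

### A local Poincaré inequality

The Hessian (2) degenerates when gaps are large. The next lemma shows that, for the observables we need, this costs only a negative power of the block length.

**Lemma 6.** Let $L=2^k\le N$. Let $F(h_1,\dots,h_L)$ be $C^1$ and invariant under adding a common constant to its arguments. Suppose its gradient $g$ satisfies $|g|^2\le1/L$. Then
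$$\operatorname{Var}F\le C\,\mathbb E\|g\|_*^2+C\sigma_0^2L^{1/2}\,\mathbb E|g|^2+C\sigma_0^4L^{-2}.$$

*Proof.* We apply Lemma 3(ii) with
$$D=(LR)^{1/16},\qquad\kappa_n=2\lambda(2n+D+A)^{-3}.$$
Let $z=(d_n-n)/(n+D)$. By (1), $\rho_n\le\max(1,z)^3$, so $(\rho_n-1)_+\le z^{64}$. By (8), and since $\varepsilon^{32}=\sigma_0^{64}(1+\log R)^{16}$,
$$\mathbb E(\rho_n-1)_+\le\frac{C\varepsilon^{32}(\log2n)^{16}}{(n+D)^{64}}\le\frac{C\varepsilon^{32}}{(LR)^3}\le\frac{C\sigma_0^2}{L^3}.\tag{17}$$

Next, $\omega(q)^2\ge c\lambda q^2\sum_{n\le\pi/|q|}n^2(n+D)^{-3}$. There are two ranges of $q$.

- If $|q|\le D^{-2}$, the terms with $n\ge D$ give $\omega^2\ge c\lambda q^2\ell(q)$. By (15), $|B|^2/\omega\le C\beta$.
- If $|q|>D^{-2}$, the term $n=1$ gives $1/\omega\le C\varepsilon D^{7/2}$. Also $|B|^2\le CD^4R^{-2}$. Hence $|B|^2/\omega\le C\sigma_0^2L^{1/2}$.

Thus every vector $f$ satisfies
$$\Gamma[B^{\mathsf T}f]\le C\|f\|_*^2+C\sigma_0^2L^{1/2}|f|^2 .$$

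The invariance of $F$ gives $\sum_ag_a=0$. So the gradient of $F$ in $u$ is
$$B^{\mathsf T}g=\sum_{a=1}^Lg_ab_a,\qquad b_a=B^{\mathsf T}(e_a-e_1),$$
where the $e_a$ are the coordinate vectors. By (16), $\Gamma[b_a]\le C\sigma_0^2L$. Lemma 3(ii) with $M=1/L$, together with (17), proves the claim. ∎

### The recursion

For an interval $I$ of $2^k\le N$ labels, let $\bar h_I$ be the average of $h$ over $I$. If $k\ge1$, let $I'$ and $I''$ be its two halves. Define
$$W_I=\frac1{|I|}\sum_{a\in I}e^{i(h_a-\bar h_I)},\qquad Y_I=\frac{\bar h_{I'}-\bar h_{I''}}2 .$$
Then
$$W_I=\tfrac12\big(e^{iY_I}W_{I'}+e^{-iY_I}W_{I''}\big).\tag{18}$$
By stationarity, the following quantities depend only on $k$:
$$m_k=\mathbb EW_I,\qquad v_k=\|W_I-m_k\|_2,\qquad\eta_k=\mathbb EY_I^2 .$$
We have $m_0=1$, $v_0=0$, and $|m_k|,v_k\le1$. By (15), (16) and (3),
$$\eta_k\le C\sigma_k^2,\qquad\mathbb EY_I^4\le C\sigma_k^4 .$$
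Splitting $I$ repeatedly into halves gives
$$\Sigma_k:=\sum_{j=1}^k\eta_j=\mathbb E\,\frac1{|I|}\sum_{a\in I}(h_a-\bar h_I)^2=\mathbb Eh_0^2-\mathbb E\bar h_I^2.\tag{19}$$

**Lemma 7.** For $2\le2^k\le N$,
$$\big|m_k-(1-\tfrac12\eta_k)m_{k-1}\big|\le C\big(\sigma_kv_{k-1}+\sigma_k^4|m_{k-1}|\big),\tag{20}$$
$$v_k\le C\sum_{j=1}^k2^{-(k-j)/2}\sigma_j\big(v_{j-1}+\sigma_j|m_{j-1}|\big)+C\sigma_k^2\,2^{-k/5}.\tag{21}$$

*Proof.* By (18),
$$m_k=m_{k-1}\mathbb E\cos Y_I+\tfrac12\mathbb E\big[(e^{iY_I}-1)(W_{I'}-m_{k-1})+(e^{-iY_I}-1)(W_{I''}-m_{k-1})\big].$$
Taylor's formula and Cauchy–Schwarz give (20).

For (21), apply Lemma 6 to $W_I$, where $I=\{1,\dots,L\}$ and $L=2^k$. With $f_a=e^{ih_a}$, its gradient is
$$g=\frac iL\,e^{-i\bar h_I}(f-\bar f_I)1_I .$$
It satisfies
$$|g|^2\le\frac1L\min\Big(1,\ \frac1L\sum_{a\in I}(h_a-\bar h_I)^2\Big).$$
Hence $\mathbb E|g|^2\le Ck\sigma_0^2/L$, by (19). By (14), the last two terms in Lemma 6 total at most $C\sigma_k^42^{-2k/5}$.

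For the first term, use the Haar decomposition $(f-\bar f_I)1_I=\sum_{j=1}^kf^{(j)}$. On the two halves of each dyadic interval $J\subset I$ of length $2^j$, the function $f^{(j)}$ takes the values
$$\pm\tfrac12(\bar f_{J'}-\bar f_{J''})=\pm\tfrac12e^{i\bar h_J}\big(e^{iY_J}W_{J'}-e^{-iY_J}W_{J''}\big).$$
Replacing $W_{J'}$ and $W_{J''}$ by $m_{j-1}$ shows that these values have $L^2$ norm at most $v_{j-1}+|m_{j-1}|\sqrt{\eta_j}$. So (16) gives
$$L^{-2}\,\mathbb E\|f^{(j)}\|_*^2\le C\,2^{j-k}\sigma_j^2\big(v_{j-1}+\sigma_j|m_{j-1}|\big)^2 .$$
Minkowski's inequality proves (21). ∎

Apart from its exponentially small last term, this system is homogeneous in $(m,v)$. It can therefore control relative errors even though $m_k$ tends to zero.

**Proposition 8.** Let $|I|=2^k\le N$.

(i) For every $\lambda$ and $R$, we have $\|W_I\|_2\le\exp\big(-\frac12\Sigma_k+K(k+1)^{1/4}\big)$.

(ii) If $\sigma_0$ is smaller than a constant depending only on $A$, then
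$$|m_k|\ge\exp\big(-\tfrac12\Sigma_k-K(k+1)^{1/4}\big),$$
and for $0\le j\le k$,
$$v_j+|m_j-m_k|\le C\sigma_0^2\,(k-j+1)\,2^{(k-j)/10}\,|m_k|.\tag{22}$$

*Proof.* Inequalities (21) and (14) give the following implication, with a fixed constant $C_1$.

> $(*)$ Suppose that $M_0\ge1$ and $M_j\ge2^{-1/10}M_{j-1}$ for $1\le j\le k$. Suppose also that $|m_j|\le M_j$ and $v_j\le\sigma_jM_j$ for $j<k$. Then $v_k\le C_1\sigma_k^2M_k$.

Indeed, the $j$-th summand in (21) is at most $C\,2^{-2(k-j)/5}\sqrt{k-j+1}\,\sigma_k^2M_k$, and $2^{-k/5}\le M_k$.

By (20), there is a constant $C_2$ with the following property. If $|m_{k-1}|\le M_{k-1}$ and $v_{k-1}\le C_1\sigma_{k-1}^2M_{k-1}$, then
$$\big|m_k-(1-\tfrac12\eta_k)m_{k-1}\big|\le C_2\sigma_k^3M_{k-1}.\tag{23}$$
Choose $\sigma_*>0$, depending only on these constants, such that $\sigma_k\le\sigma_*$ implies
$$C_1\sigma_k\le1,\qquad\tfrac12\eta_k+C_2\sigma_k^3\le1-2^{-1/10}.$$

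(i) Choose $k_0$ with $\sigma_{k_0}\le\sigma_*$, and $M\ge1$ with $C_1\sigma_{k_0}^2M\ge1$. Put $M_k=M$ for $k\le k_0$, and
$$M_k=\big(1-\tfrac12\eta_k+C_2\sigma_k^3\big)M_{k-1}\qquad(k>k_0).$$
We claim that
$$|m_k|\le M_k,\qquad v_k\le\min(\sigma_k,C_1\sigma_k^2)\,M_k .$$
For $k\le k_0$ this follows from $|m_k|,v_k\le1$. For larger $k$ it follows by induction from (23) and $(*)$. Since $\sum_{j\le k}\sigma_j^3\le K(k+1)^{1/4}$, part (i) follows.

(ii) Compute the constants for $\sigma_0\le1$, and assume $\sigma_0\le\min(1,\sigma_*)$. Take $M_k=|m_k|$. We prove by induction that
$$|m_k|\ge2^{-1/10}|m_{k-1}|,\qquad v_k\le C_1\sigma_k^2|m_k| .$$
The induction starts from $m_0=1$ and $v_0=0$. At each step, (23) gives
$$\Big|\frac{m_k}{m_{k-1}}-1+\frac{\eta_k}2\Big|\le C_2\sigma_k^3.\tag{24}$$
This proves the first inequality, and $(*)$ then proves the second.

By (24), $\log|m_k|\ge-\frac12\Sigma_k-C\sum_{j\le k}\sigma_j^3$, which is the stated lower bound. Also by (24), $|m_i-m_{i-1}|\le C\sigma_0^2|m_{i-1}|$. Summing over $j<i\le k$ and using $|m_i|\le2^{(k-i)/10}|m_k|$ gives (22). ∎

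## 6. Proof of Theorem 1(b) and (c)

Let $\tilde u_j=R^{-1}\sum_{a=0}^{R-1}u_{j+a}$. For the lower bounds we take $\Lambda=\Lambda(A)$ large, so that $\sigma_0\le\Lambda^{-1/4}$ is as small as required below.

**The correlation $G_R(n)$.** Take $h_j=2\pi(\tilde u_{j+n}-\tilde u_j)$. Choose $k$ with $2^k\le n<2^{k+1}$, and an interval $I$ of length $2^k$. By stationarity,
$$G_R(n)=\mathbb Ee^{ih_0}=\mathbb E\big[e^{i\bar h_I}W_I\big].$$
Applying (15) to $\tilde u$ gives
$$\mathbb E\bar h_I^2\le C\sigma_0^2\big\langle|q|^{-1}|e^{iqn}-1|^2|\chi_{2^k}|^2\big\rangle\le C\sigma_0^2\big\langle\min(n,\,n^{-2}|q|^{-3})\big\rangle\le C\sigma_0^2 .$$
So (19) and (13) give
$$\Sigma_k=2c_\lambda\sqrt{\log n}+O(1).$$

The upper bound follows from $|G_R(n)|\le\|W_I\|_2$ and Proposition 8(i). For small $\sigma_0$, (22) gives
$$|G_R(n)-m_k|\le v_k+|m_k|\,\|\bar h_I\|_2\le C\sigma_0|m_k|\le\tfrac12|m_k| .$$
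The lower bound then follows from Proposition 8(ii).

**The peak $P_R(L)$.** Now take $h=2\pi\tilde u$. By (19) and (13),
$$\Sigma_j=c_\lambda\sqrt{j\log2}+O(1)\qquad(2^j\le N).\tag{25}$$
Choose $k$ with $2^k\le L<2^{k+1}$. Using the binary expansion of $L$, partition $\{1,\dots,L\}$ into intervals $I_j$ of distinct lengths $2^j$, the longest being $I_k$. Then
$$P_R^\circ(L)=\|Z\|_2^2,\qquad Z=\sum_j\frac{2^j}L\,e^{i(\bar h_{I_j}-\bar h_{I_k})}\,W_{I_j}.$$

By (25), $\Sigma_k-\Sigma_j\le K(1+\sqrt{k-j})$. Proposition 8(i) therefore gives
$$\|Z\|_2\le\sum_{j\le k}2^{j-k}\exp\big(-\tfrac12\Sigma_j+K(k+1)^{1/4}\big)\le\exp\big(-\tfrac12\Sigma_k+K(k+1)^{1/4}\big),$$
after enlarging $K$.

For the lower bound, the multiplier taking $h$ to $\bar h_{I_j}-\bar h_{I_k}$ has modulus at most $C\min(L|q|,1,2^{-j}/|q|)$. By (15),
$$\|\bar h_{I_j}-\bar h_{I_k}\|_2^2\le C\sigma_0^2\big\langle\min(L,\,|q|^{-1},\,4^{-j}|q|^{-3})\big\rangle\le C\sigma_0^2(k-j+1).$$
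The weights $2^j/L$ sum to one. So for small $\sigma_0$, (22) gives
$$\|Z-m_k\|_2\le\sum_j2^{j-k}\Big(v_j+|m_j-m_k|+|m_k|\,\|\bar h_{I_j}-\bar h_{I_k}\|_2\Big)\le C\sigma_0|m_k|\le\tfrac12|m_k| .$$
Hence $P_R^\circ(L)\ge\frac14|m_k|^2$.

By (25) and Proposition 8, $P_R^\circ(L)$ satisfies the upper bound in (b) and, under the hypothesis of (c), the lower bound in (c). By (9), replacing $P_R^\circ$ by $P_R$ costs $O(L^{-1}\log L)$. This is negligible compared with either bound once $L\ge L_0$. ∎
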